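# The Tate modules of abelian varieties over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any finite extension of $\mathbb Q_p$. We determine which $p$-adic representations of $G_K$ are Tate modules of abelian varieties over $K$. There is no restriction on $p$, on the dimension, on the ramification or on the type of reduction. We also solve the $\ell$-adic problem, $\ell\neq p$, over every nonarchimedean local field.

## 1. Introduction

### Previous results

Volkov [V1] characterised the representations $V_\ell(E)$, including $\ell=p$, for elliptic curves $E/\mathbb Q_p$ with $p\ge5$. The strongest later results known to me are the following.

- Volkov [V2, Thm. 5.7] characterised $V_p(A)$ for abelian varieties over $\mathbb Q_p$ that acquire *good* reduction over a *tame* extension. Her hypothesis $p\ne2$ is unnecessary by a theorem of Kisin; see [V3].
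- Bosco [Bo1] classified $V_3(E)$ for elliptic curves over $\mathbb Q_3$ with potentially good reduction. His thesis [Bo2] studies wild potentially good reduction in low dimension.
- The inertial types of elliptic curves were classified over $\mathbb Q_p$ by Dembélé, Freitas and Voight [DFV], and over all $p$-adic fields by Castro-Moreno, Florit and Freitas [CFF].
- In arbitrary dimension with wild ramification, coarser invariants have been studied: the abstract finite monodromy groups (Silverberg–Zarhin and Philip; see [P]), and the dimensions of absolutely irreducible Tate modules (Konstantinou [Kon]).

### Conventions

Let $K$ be a nonarchimedean local field with residue field of order $q=p^f$. Let $W\supset I$ be its Weil and inertia groups. Write $\deg:W\to\mathbb Z$ for the map sending an arithmetic Frobenius lift $\Phi$ to $1$, and put $\omega=q^{\deg}$. Representations of $W$ are finite-dimensional and trivial on an open subgroup of $I$.

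Fix embeddings $\overline{\mathbb Q}_\ell\hookrightarrow\mathbb C$. An $\ell$-adic representation $V$ of $G_K$ has a complex Weil–Deligne representation $\mathrm{WD}(V)$; for $\ell=p$ we assume $\operatorname{char}K=0$ and $V$ de Rham. All functors are covariant, so $\mathrm{WD}(\mathbb Q_\ell(1))=\omega$. We do not semisimplify. The Hodge–Tate weight of $\mathbb Q_p(1)$ is $1$.

A *Weil number of weight $i$* is an algebraic integer all of whose conjugates have absolute value $q^{i/2}$. We call a Weil–Deligne representation $r$ **pure** if:

- $W$ acts semisimply;
- the eigenvalues of $\Phi$ are Weil numbers of weight $0$, $1$ or $2$;
- in the resulting decomposition $r=r_0\oplus r_1\oplus r_2$, the operator $N$ maps $r_0$ isomorphically onto $r_2$.

We call $r$ **rational** if all elements of $W$ have rational trace.

A power of $r(\Phi)$ is central in $r(W)$, so the $r_i$ are $W$-stable. By Kronecker's theorem $r_0$ has finite image. A pure $r$ is isomorphic to $r_1\oplus(r_0\otimes\mathrm{Sp})$, where $\mathrm{Sp}$ is the Weil–Deligne representation of a Tate curve.

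### The new results

**Theorem A.** *Let $K/\mathbb Q_p$ be finite and let $V$ be a $\mathbb Q_p$-representation of $G_K$. There is an abelian variety $A/K$ with $V_p(A)\simeq V$ if and only if:*

- **(A1)** *$V$ is de Rham with Hodge–Tate weights in $\{0,1\}$;*
- **(A2)** *there is a perfect alternating $G_K$-equivariant pairing $V\times V\to\mathbb Q_p(1)$;*
- **(A3)** *$r=\mathrm{WD}(V)$ is pure and rational;*
- **(A4)** *for each prime $\ell\neq p$ dividing the order of $r(I)$, the representation of $W$ underlying $r$ has a model over $\mathbb Q_\ell$.*

Condition (A4) is empty when $r(I)$ is a $p$-group, in particular when $V$ is semistable. In general it cannot be dropped (Example 8.1).

The $\ell$-adic theorem uses a numerical invariant. Let $\rho$ be an irreducible complex representation of $W$ with algebraic Frobenius eigenvalues. Call a finite Galois extension $L/K$ *adapted* to $\rho$ if $I_L$ acts trivially and $W_L$ acts by scalars. Such $L$ exist, because a power of $\rho(\Phi)$ is scalar. Let $q_L$ be the order of the residue field of $L$, and let $\pi$ be the scalar by which its arithmetic Frobenius acts.

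The $\mathbb Q$-span $R_\rho$ of $\rho(W)$ is a central simple algebra over the trace field $F=F_\rho$ (see §2). If $\rho$ has weight one, define for each place $v$ of $F$
$$
\delta_v(\rho)=s_v-\operatorname{inv}_v(R_\rho)\in\mathbb Q/\mathbb Z,\qquad
s_v=\begin{cases}[F_v:\mathbb Q_p]\,\dfrac{\operatorname{ord}_v\pi}{\operatorname{ord}_vq_L}&v\mid p,\\ 1/2&v\text{ real},\\0&\text{otherwise.}\end{cases}
$$
This is independent of $L$. Let $d(\rho)$ be the least common multiple of the orders of the $\delta_v(\rho)$.

**Theorem B.** *Let $K$ be any nonarchimedean local field, let $\ell\ne p$, and let $V$ be a $\mathbb Q_\ell$-representation of $G_K$. Put $r=\mathrm{WD}(V)$. There is an abelian variety $A/K$ with $V_\ell(A)\simeq V$ if and only if:*

- **(B1)** *$r$ is pure and rational;*
- **(B2)** *$r_0$ has a model over $\mathbb Q$;*
- **(B3)** *the multiplicity of each irreducible constituent $\rho$ of $r_1$ is divisible by $d(\rho)$.*

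**Corollary C (compatible systems).** *Let $K/\mathbb Q_p$ be finite. For every prime $\ell$ let $V_\ell$ be a $\mathbb Q_\ell$-representation of $G_K$. There is a single $A/K$ with $V_\ell(A)\simeq V_\ell$ for all $\ell$ if and only if $V_p$ satisfies (A1)–(A3) and all the $\mathrm{WD}(V_\ell)$ are isomorphic.*

**Corollary D (summands).** *Let $K/\mathbb Q_p$ be finite. A $\mathbb Q_p$-representation $V$ of $G_K$ is a direct summand of $V_p(A)$ for some $A/K$ if and only if it satisfies (A1) and $\mathrm{WD}(V)$ is pure.*

**Corollary E (elliptic curves).** *Let $V$ be a two-dimensional $\mathbb Q_\ell$-representation of $G_K$ with determinant $\mathbb Q_\ell(1)$.*

1. *If $\ell=p$ and $\operatorname{char}K=0$, then $V$ comes from an elliptic curve over $K$ if and only if (A1) and (A3) hold.*
2. *If $\ell\ne p$, then $V$ comes from an elliptic curve over $K$ if and only if $r=\mathrm{WD}(V)$ is pure and rational and is not of the following form: $r=\chi\oplus\bar\chi$, where $\mathbb Q(\chi)$ is an imaginary quadratic field in which $p$ splits, and $p\mid\operatorname{tr}r(\Phi)$.*

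The exception in (2) does not occur when $q=p$. For $K=\mathbb Q_p$ and $p\geq5$, Corollary E gives the criteria of [V1]. Compared with [V2], Theorem A removes all three restrictions: the base field $\mathbb Q_p$, tameness, and potentially good reduction.

### Method

For potentially good reduction we follow Volkov's plan: construct a special fibre, lift it with a polarisation, and descend. We replace her explicit analysis of tame cyclic algebras by a local–global argument that works for any inertia group (§3). Its Brauer group computation is in the spirit of Kottwitz's Honda–Tate theory with coefficients [Kot].

For general reduction we show that a representation comes from a 1-motive once its graded pieces do and its monodromy is rational (§5). We then choose rational structures on the graded pieces for which the given pairing is a polarisation (§6). Lifting and degeneration with a finite group action are also used in Philip's work on monodromy groups (see [P]).

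Throughout, $L/K$ is finite Galois with group $\Gamma$ and residue field $k_L$. For an object $M$ over $L$, $\mathcal O_L$ or $k_L$, we write $\gamma M$ for its base change along $\gamma\in\Gamma$. We put $\operatorname{Hom}^0=\operatorname{Hom}\otimes\mathbb Q$. A *$\mathbb Q$-polarisation* is a positive rational multiple of a polarisation.

## 2. Linear algebra

### Schur indices

Let $\rho$, $L$ and $\pi$ be as above. The algebra $R_\rho$ is a quotient of a twisted group algebra of $\Gamma$ over $\mathbb Q(\pi)$, so it is finite-dimensional and semisimple. Its centre consists of scalars, hence is a field $F$. By Burnside's theorem $R_\rho\otimes_F\mathbb C=\operatorname{End}_{\mathbb C}(\rho)$. So $F$ is the trace field, and the simple $R_\rho\otimes_{\mathbb Q}\mathbb C$-modules are the conjugates $\rho^\iota$, for $\iota:F\hookrightarrow\mathbb C$.

Let $r$ be a semisimple rational representation of $W$. Conjugate irreducibles have the same multiplicity $m(\rho)$ in $r$. The usual theory of Schur indices and the Albert–Brauer–Hasse–Noether theorem give:

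**(S)** For a place $u$ of $\mathbb Q$, the representation $r$ has a model over $\mathbb Q_u$ if and only if $m(\rho)\operatorname{inv}_v(R_\rho)=0$ for all $\rho$ and all $v\mid u$. It has a model over $\mathbb Q$ if and only if it has one over every $\mathbb Q_u$.

**Lemma 2.1.** *Suppose the eigenvalues of $\rho(\Phi)$ are Weil numbers. If $v$ is a finite place of $F$ not dividing $p\,|\rho(I)|$, then $\operatorname{inv}_v(R_\rho)=0$.*

*Proof.* Let $\mathcal O$ be the ring of integers of $F_v$. Since $\pi\in\mathcal O^\times$, the $\mathcal O$-span $\Lambda$ of $\rho(W)$ is an order in $R_\rho\otimes_FF_v$. Take a finite extension of $F_v$, with integers $\mathcal O'$, that splits both $R_\rho$ and the finite group $\rho(I)$. Choose a stable $\mathcal O'$-lattice $P$ in the corresponding model of $\rho$.

Since $W/I$ is cyclic, Clifford theory shows that $\rho|_I$ is a sum of distinct irreducibles permuted transitively by $\Phi$. Their reductions are absolutely irreducible and distinct, because $v\nmid|\rho(I)|$. So the reduction of $P$ is absolutely irreducible.

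By Burnside's theorem and Nakayama's lemma, $\Lambda\otimes\mathcal O'\to\operatorname{End}(P)$ is surjective. It is bijective by comparing ranks. Thus $\Lambda$ is an Azumaya algebra, and $\operatorname{Br}(\mathcal O)=0$. ∎

### Filtered modules

Suppose $\operatorname{char}K=0$. Let $L_0$ be the maximal subfield of $L$ unramified over $\mathbb Q_p$, and put $f_L=[L_0:\mathbb Q_p]$.

De Rham representations are potentially semistable [Be]. The functor $D(V)=(B_{\rm st}\otimes V)^{G_L}$ is a tensor equivalence from representations of $G_K$ that are semistable over $L$ to weakly admissible filtered $(\varphi,N,\Gamma)$-modules [CF]. Weak admissibility means that $t_H=t_N$ on the module and $t_H\le t_N$ on its subobjects. It suffices to test $\Gamma$-stable subobjects [F2, 4.4.9].

On a $(\varphi,\Gamma)$-module, $w\in W$ acts $L_0$-linearly by $\bar w\varphi^{-f\deg w}$, where $\bar w$ is the image of $w$ in $\Gamma$. Together with $N$, this defines $\mathrm{WD}(V)$. The next lemma is well known; compare [V1, §1.2].

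**Lemma 2.2.** *For $(\varphi,\Gamma)$-modules $D,D'$ we have*
$$L_0\otimes_{\mathbb Q_p}\operatorname{Hom}_{\varphi,\Gamma}(D,D')=\operatorname{Hom}_W(D,D').$$
*Hence $D$ embeds in $D'$, or is isomorphic to $D'$, or is semisimple, as soon as the same holds for the complex Weil representations.*

*Proof.* Conjugation by $\varphi$ acts semilinearly on the right side. Its $f_L$-th power is trivial, since the Frobenius of $L$ acts by $\varphi^{-f_L}$. Its fixed vectors are the morphisms of $(\varphi,\Gamma)$-modules, so Hilbert 90 gives the formula. The consequences follow because injectivity is a Zariski open condition, and the existence of a retraction onto a submodule is a linear condition. ∎

### Approximation

**Lemma 2.3.** *Let $(E,\dagger)$ be a finite-dimensional $\mathbb Q$-algebra with involution, and let $E^+$ be its subspace of symmetric elements. Let $h\in E^+\otimes\mathbb Q_p$ be invertible, and let $\Omega\subset E^+\otimes\mathbb R$ be nonempty and open. Then $g^\dagger hg\in E^+\cap\Omega$ for some $g\in(E\otimes\mathbb Q_p)^\times$.*

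*Proof.* The derivative of $g\mapsto g^\dagger hg$ at $1$ sends $h^{-1}s/2$ to $s$, for every symmetric $s$. So the image of $(E\otimes\mathbb Q_p)^\times$ contains a nonempty open subset of $E^+\otimes\mathbb Q_p$. Now use the density of $E^+$ in $(E^+\otimes\mathbb Q_p)\times(E^+\otimes\mathbb R)$. ∎

## 3. Honda–Tate theory for representations of $W$

A **$\Gamma$-variety** is an abelian variety $S/k_L$ with quasi-isogenies $a_\gamma:\gamma S\to S$ satisfying $a_{\gamma\gamma'}=a_\gamma\circ\gamma(a_{\gamma'})$. Let $\operatorname{Hom}_\Gamma(S,S')\subset\operatorname{Hom}^0(S,S')$ consist of the maps compatible with the $a_\gamma$.

For $\ell\ne p$, an element $g\in G_K$ acts on $V_\ell S$ by the natural map $V_\ell S\to V_\ell(\bar gS)$ followed by $a_{\bar g}$. When $\operatorname{char}K=0$, the dual $D(S)$ of $H^1_{\rm cris}(S)[1/p]$ is likewise a $(\varphi,\Gamma)$-module. Its slopes lie in $[-1,0]$.

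As in [ST], $W$ acts through $\operatorname{End}^0(S)$. Indeed, for $\deg w=n\ge0$, let $[w]$ be the relative $q^n$-Frobenius $S\to\bar wS$ followed by $a_{\bar w}$. It acts as $w$ on $V_\ell S$ and as $\bar w\varphi^{-fn}$ on $D(S)$. So $w\mapsto[w]$ extends to a homomorphism $W\to\operatorname{End}^0(S)^\times$.

The subgroup $W_L$ acts by powers of the Frobenius endomorphism of $S$, so $W$ acts semisimply. Traces of endomorphisms are rational and independent of the realisation. Hence all the $V_\ell S$ and $D(S)$ give the same complex representation $r(S)$, which is rational of weight one.

An element of $\operatorname{Hom}^0(S,S')$ is compatible with the $a_\gamma$ exactly when it commutes with all $[w]$. Tate's isogeny theorems [T1], [WM] therefore give
$$
\operatorname{Hom}_\Gamma(S,S')\otimes\mathbb Q_\ell=\operatorname{Hom}_W(V_\ell S,V_\ell S'),\qquad
\operatorname{Hom}_\Gamma(S,S')\otimes\mathbb Q_p=\operatorname{Hom}_{\varphi,\Gamma}(D(S),D(S')).\tag{3.1}
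$$
In particular $\operatorname{End}_\Gamma(S)$ is semisimple. So, up to isogeny, $S$ is a product of *simple* $\Gamma$-varieties, meaning those whose endomorphism algebra is a division algebra.

For any polarisation $\lambda$ of $S$, the sum $\lambda_0=\sum_\gamma(a_\gamma^{-1})^*(\gamma\lambda)$ is an *invariant* $\mathbb Q$-polarisation: $a_\gamma^*\lambda_0=\gamma\lambda_0$. Its Weil pairing is $W$-invariant with multiplier $\omega$. Its Rosati involution preserves $\operatorname{End}_\Gamma(S)$.

**Proposition 3.1.** *Let $\rho$ be irreducible of weight one, with $L$ adapted to $\rho$. Then $\rho$ occurs in $r(S)$ for a simple $\Gamma$-variety $S$. For any such $S$, the algebra $\Delta=\operatorname{End}_\Gamma(S)$ has centre $F_\rho$ and invariants $\delta_v(\rho)$, and*
$$r(S)\simeq\bigoplus_{\iota:F_\rho\hookrightarrow\mathbb C}(\rho^\iota)^{\oplus d(\rho)}.$$

*Proof.* By Honda's theorem [T2], $\pi$ is a Frobenius eigenvalue of some abelian variety $C/k_L$. Permuting the factors makes $\prod_\gamma\gamma C$ a $\Gamma$-variety with Tate module $\operatorname{Ind}_{W_L}^WV_\ell C$. By Frobenius reciprocity, $\rho$ occurs in one of its simple factors.

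Now let $S$ be any simple $\Gamma$-variety in which $\rho$ occurs. Put $H=\operatorname{End}^0(S)$ and let $R\subset H$ be the $\mathbb Q$-span of the $[w]$. Then $R$ is semisimple and its centraliser is $\Delta$. The centre of $R$ lies in the division algebra $\Delta$, so $R$ is simple. The surjection $R\to R_\rho$ is therefore an isomorphism. It sends the Frobenius endomorphism to $\pi$.

By Tate's theorem [T2], $H$ is central simple over $\mathbb Q(\pi)$, and $H\otimes_{\mathbb Q(\pi)}F$ has invariants $s_v$. By the double centraliser theorem, $\Delta$ has centre $F$ and
$$[\Delta]+[R]=[H\otimes_{\mathbb Q(\pi)}F]\quad\text{in }\operatorname{Br}(F).$$
So $\Delta$ has invariants $\delta_v(\rho)$ and degree $d(\rho)$.

Finally, $r(S)$ is an $R\otimes\mathbb C$-module, so $r(S)=\bigoplus(\rho^\iota)^{\oplus m_\iota}$. By (3.1), $\Delta\otimes_{F,\iota}\mathbb C=M_{m_\iota}(\mathbb C)$. Hence $m_\iota=d(\rho)$. ∎

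For any $\Gamma$-variety $S$, the field $L$ is adapted to all constituents of $r(S)$, because the Frobenius endomorphism is central. We obtain:

**(HT)** A semisimple rational representation of weight one has the form $r(S)$ if and only if $d(\rho)\mid m(\rho)$ for all its constituents $\rho$. Any $L$ adapted to all the constituents can be used.

**Proposition 3.2.** *Let $\operatorname{char}K=0$. Let $D$ be a $(\varphi,\Gamma)$-module whose Weil representation $r$ is semisimple, rational and of weight one. Suppose that $r$ has a perfect alternating pairing with multiplier $\omega$, and that it satisfies (A4). Then $D\simeq D(S)$ for a $\Gamma$-variety $S$.*

*Proof.* The field $L$ is adapted to each constituent $\rho$, because $\varphi^{f_L}$ commutes with $W$. Let $m$ be the multiplicity of $\rho$. By (HT) and Lemma 2.2, it suffices to prove that $m\delta_v(\rho)=0$ for every $v$. At complex places there is nothing to prove.

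*Finite $v\nmid p$.* Here $\delta_v=-\operatorname{inv}_vR_\rho$. Apply (S) and Lemma 2.1.

*$v\mid p$.* By (HT), $r^{\oplus n}=r(S')$ for some $n\geq1$ and some $S'$. By Lemma 2.2, $D^{\oplus n}\simeq D(S')$. So (3.1) gives
$$\operatorname{End}_\Gamma(S')\otimes\mathbb Q_p\simeq M_n(\operatorname{End}_{\varphi,\Gamma}D).$$
The simple factor on the left belonging to $(\rho,v)$ has degree $nm$ and invariant $\delta_v(\rho)$. It is an $n\times n$ matrix algebra over a central simple algebra of degree $m$. Hence $m\delta_v(\rho)=0$.

*Real $v$.* Let $v$ be given by $\iota:F\to\mathbb R$, and assume $\delta_v=1/2$. Take $S$ and $\Delta$ as in Proposition 3.1, with an invariant $\mathbb Q$-polarisation. The Rosati involution is positive and $F$ has a real place, so the involution is trivial on $F$. The Weil pairing is therefore perfect on the isotypic component $\rho^\iota\otimes P$ of $r(S)$, where $P$ is the simple $\Delta\otimes_{F,\iota}\mathbb C$-module.

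On this component the pairing is $\beta\otimes\beta'$. Here $\beta$ is the pairing on $\rho^\iota$ with multiplier $\omega$, unique up to a scalar, and $\beta'$ induces the Rosati involution. Now $\Delta\otimes_{F,\iota}\mathbb R$ is a matrix algebra over Hamilton's quaternions, and every positive involution of such an algebra has symplectic type. So $\beta'$ is alternating and $\beta$ is symmetric.

The alternating pairing on $r$ thus induces a perfect alternating pairing on the multiplicity space of $\rho^\iota$. That space has dimension $m$, so $m$ is even. ∎

## 4. Descent and lifting

Let $M$ be an abelian variety or a 1-motive over $L$, and let $\ell\neq\operatorname{char}K$. Let $V$ be a representation of $G_K$ with an identification $V|_{G_L}=V_\ell M$. An element $g\in G_K$ above $\gamma$ induces $g_*:V_\ell M\to V_\ell(\gamma M)$. Put
$$\alpha_\gamma=g|_V\circ g_*^{-1}:V_\ell(\gamma M)\longrightarrow V_\ell M.$$
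This map is $G_L$-equivariant and depends only on $\gamma$. We call it *algebraic* if it comes from $\operatorname{Hom}^0(\gamma M,M)$.

The following is a form of descent up to isogeny; compare [Ri, §8] and [V1, §4.3].

**Lemma 4.1.** *If $M$ is an abelian variety and all $\alpha_\gamma$ are algebraic, then $V\simeq V_\ell A$ for an abelian variety $A/K$.*

*Proof.* Let $\tilde A=\operatorname{Res}_{L/K}M$, so that $V_\ell\tilde A=\bigoplus_\gamma V_\ell(\gamma M)$. The maps
$$s=\sum_\gamma\alpha_\gamma:V_\ell\tilde A\to V,\qquad i=|\Gamma|^{-1}(\alpha_\gamma^{-1})_\gamma:V\to V_\ell\tilde A$$
are $G_K$-equivariant, and $si=1$. The idempotent $is$ has matrix entries $|\Gamma|^{-1}\alpha_{\gamma'}^{-1}\alpha_\gamma$, so it lies in $\operatorname{End}^0(\tilde A_L)$. It commutes with $G_K$, so it is defined over $K$. Take $A$ to be its image. ∎

**Proposition 4.2.** *Let $\operatorname{char}K=0$. Let $U$ be a representation of $G_K$ that is crystalline over $L$ and satisfies (A1), with a pairing $\psi$ as in (A2). Suppose $D(U)\simeq D(S)$ as $(\varphi,\Gamma)$-modules, for a $\Gamma$-variety $S$. Then $U|_{G_L}$ can be identified with $V_pB$, for an abelian scheme $B/\mathcal O_L$, in such a way that $\psi$ comes from a $\mathbb Q$-polarisation and all $\alpha_\gamma$ are algebraic.*

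*Proof.* By the theorem of Breuil and Kisin [Ki, Cor. 2.2.6], valid for all $p$, we have $U|_{G_L}=V_p\mathcal G$ for a $p$-divisible group $\mathcal G/\mathcal O_L$. By Tate's full faithfulness theorem [T3], the $\alpha_\gamma$ and $\psi$ define quasi-isogenies $\alpha_\gamma:\gamma\mathcal G\to\mathcal G$ and $\psi:\mathcal G\to\mathcal G^\vee$. They satisfy $\psi^\vee=-\psi$ and $\alpha_\gamma^*\psi=\gamma\psi$.

The crystalline comparison [F1] identifies $D(U)$ functorially with the isocrystal of the special fibre $\mathcal G_0$. The action of $\Gamma$ is the one given by the $\alpha_\gamma$. So our hypothesis provides a quasi-isogeny $j:S[p^\infty]\to\mathcal G_0$ carrying the $a_\gamma$ to the $\alpha_\gamma$.

Choose an invariant $\mathbb Q$-polarisation $\lambda_0$ of $S$, with Rosati involution $\dagger$ on $E=\operatorname{End}_\Gamma(S)$. On $S[p^\infty]$, both $j^*\psi$ and $\lambda_0$ are invariant and antisymmetric. By (3.1), $j^*\psi=\lambda_0h$ with $h=h^\dagger\in(E\otimes\mathbb Q_p)^\times$.

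Replacing $j$ by $jg$, with $g\in(E\otimes\mathbb Q_p)^\times$, replaces $h$ by $g^\dagger hg$. By Lemma 2.3 we may assume that $h\in E$ and that $h$ is close to $1$ in $E\otimes\mathbb R$. Then $\lambda=\lambda_0h$ is a $\mathbb Q$-polarisation, since the ample cone is open.

Replace $S$ by an isogenous variety so that $j$ is an isomorphism. The Serre–Tate theorem [Ka] gives a formal abelian scheme $B$ with special fibre $S$ and $p$-divisible group $\mathcal G$. It also shows that positive integer multiples of $\lambda$ and of the $a_\gamma$ lift, because they lift on $p$-divisible groups. The lifted polarisation gives a line bundle that is ample on the special fibre. By Grothendieck's existence theorem, $B$ and these morphisms are algebraic. ∎

## 5. 1-motives

### Uniformisation

In this paper a **1-motive** $M=[u:Y\to G]$ over $L$ consists of:

- lattices $X,Y$, that is, free abelian groups of finite rank;
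- an extension $G$, over $\mathcal O_L$, of an abelian scheme $B$ by the torus $T=X\otimes\mathbb G_m$;
- a homomorphism $u:Y\to G(L)$.

Let $\varpi$ be a uniformiser of $L$. The map $G(\mathcal O_L)\to B(\mathcal O_L)=B(L)$ is surjective, so
$$G(L)=G(\mathcal O_L)\times\{x(\varpi):x\in X\}.$$
Projecting $u$ to the second factor gives $\nu_M:Y\to X$.

The representation $V_\ell M$ is the extension of $Y\otimes\mathbb Q_\ell$ by $V_\ell G$ with class $\kappa\circ u$, where $\kappa:G(L)\otimes\mathbb Q\to H^1(L,V_\ell G)$ is the Kummer map. Its graded pieces are $X\otimes\mathbb Q_\ell(1)$, $V_\ell B$ and $Y\otimes\mathbb Q_\ell$.

The Cartier dual $M^\vee$ has lattice $X^\vee$, abelian part $B^\vee$ and torus $Y^\vee\otimes\mathbb G_m$. The map $\nu_{M^\vee}$ is the transpose of $\nu_M$, and $V_\ell(M^\vee)=(V_\ell M)^\vee(1)$. We suppress the universal signs in these identifications. They could only interchange "positive" and "negative" below, and Lemma 2.3 produces either sign on each graded piece.

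We use the uniformisation theorem of Mumford, Raynaud and Faltings–Chai ([FC, Ch. II–III], [Ra, §4]) in the following form.

**(U1)** An abelian variety over $L$ with split semistable reduction is the rigid quotient $G/u(Y)$ for a 1-motive $M$ with $\nu_M\otimes\mathbb Q$ bijective. The passage to $M$ is fully faithful, commutes with automorphisms of the local field $L$, and preserves $V_\ell$. For $\ell\neq p$, the monodromy operator is a nonzero multiple of $\nu_M$.

**(U2)** A 1-motive $M$ with $\nu_M\otimes\mathbb Q$ bijective arises in this way if there is a morphism $\lambda:M\to M^\vee$ that induces a polarisation of $B$, and for which $\langle\nu_My,\lambda y'\rangle$ is a symmetric positive definite form on $Y$.

The usual statement of (U2) also requires $\lambda$ to equal its transpose $\lambda'$. This follows from our hypotheses. Compatibility of $\lambda$ with $\nu$ gives $\langle\nu_My,\lambda'y'\rangle=\langle\nu_My',\lambda y\rangle$. So $\lambda$ and $\lambda'$ agree on $Y$, and by transposition on $T$. They also agree on $B$. They are therefore equal, since $\operatorname{Hom}(B,\mathbb G_m)=0$.

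### Recognising 1-motives

Assume now that $\operatorname{char}K=0$. A **framing** of a $p$-adic representation $V$ of $G_L$ is a filtration $V''\subset V'\subset V$ with isomorphisms
$$V''\simeq X\otimes\mathbb Q_p(1),\qquad V'/V''\simeq V_pB,\qquad V/V'\simeq Y\otimes\mathbb Q_p,$$
where $X,Y$ are lattices and $B/\mathcal O_L$ is an abelian scheme.

Suppose $V$ is semistable. Since $N$ raises weights by two, it factors through a map $D(V/V')\to D(V'')$. Since $N\varphi=p\varphi N$, this map comes from a $\mathbb Q_p$-linear map
$$n_V:Y\otimes\mathbb Q_p\to X\otimes\mathbb Q_p.$$
We normalise $N$ so that $n_V=1$ for the Kummer extension of $\varpi$.

**Proposition 5.1.**

1. *For a 1-motive $M$, the representation $V_pM$ is semistable, and $n_{V_pM}=\nu_M$.*
2. *Let $V$ be framed and semistable, with $n_V(Y\otimes\mathbb Q)\subset X\otimes\mathbb Q$. After replacing $X$ and $Y$ by commensurable lattices, there is a 1-motive $M$ with $V\simeq V_pM$ as framed representations.*
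3. *Every $G_L$-map $h:V_pM_1\to V_pM_2$ respects the filtrations. It lies in $\operatorname{Hom}^0(M_1,M_2)$ if its graded pieces lie in $\operatorname{Hom}^0(X_1,X_2)$, $\operatorname{Hom}^0(B_1,B_2)$ and $\operatorname{Hom}^0(Y_1,Y_2)$.*

*Proof.* We use two facts about Kummer maps.

First, $\kappa$ is injective on $G(L)\otimes\mathbb Q$. Indeed, $G(L)$ is the product of a lattice, a finite free $\mathbb Z_p$-module and a finite group, and its $p$-adic completion injects into $H^1(L,T_pG)$.

Second, $\kappa$ identifies $B(L)\otimes\mathbb Q$ with the space of de Rham classes in $H^1(L,V_pB)$ [BK, Ex. 3.11]. Apply this to $B^\vee$, and use Cartier duality and the Weil–Barsotti formula $\operatorname{Ext}(B,T)=X\otimes B^\vee(\mathcal O_L)$. We find that $G\mapsto V_pG$ induces a bijection
$$\operatorname{Ext}(B,T)\otimes\mathbb Q\ \xrightarrow{\ \sim\ }\ \{\text{de Rham classes in }\operatorname{Ext}^1_{G_L}(V_pB,V_pT)\}.\tag{5.1}$$

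(1) The representation $V_pG$ comes from a $p$-divisible group over $\mathcal O_L$, so it is crystalline. The semistable classes form a subspace $H_{\rm st}\subset H^1(L,V_pG)$. Since $D$ is exact, monodromy defines a $\mathbb Q_p$-linear map $n:H_{\rm st}\to X\otimes\mathbb Q_p$.

For $z\in G(\mathcal O_L)$, the extension $\kappa(z)$ comes from the $p$-divisible group of $[\mathbb Z\to G]$ over $\mathcal O_L$. So it is crystalline and $n\kappa(z)=0$. For $x\in X$, the class $\kappa(x(\varpi))$ is a pushout of the Kummer class of $\varpi$. So it is semistable and $n\kappa(x(\varpi))=x$. This proves (1).

(2) By (5.1), after rescaling $X$ we have $V'=V_pG$ for some $G$. Then $V$ is given by a homomorphism $c:Y\to H_{\rm st}$. Fix $y\in Y$.

The image of $c(y)$ in $H^1(L,V_pB)$ is de Rham, so it comes from $B(L)\otimes\mathbb Q$. Lift this element to $z\in G(\mathcal O_L)\otimes\mathbb Q$. Then $c(y)-\kappa(z)$ comes from
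$$H^1(L,V_pT)=\kappa\bigl(T(\mathcal O_L)\otimes\mathbb Q\bigr)\ \oplus\ (X\otimes\mathbb Q_p)\cdot\kappa(\varpi).$$
Absorbing the first component into $z$, we get $c(y)=\kappa(z)+x\cdot\kappa(\varpi)$ with $x\in X\otimes\mathbb Q_p$.

By the computation in (1), $x=n_V(y)$, which lies in $X\otimes\mathbb Q$. So $c(y)\in\kappa(G(L)\otimes\mathbb Q)$. After rescaling $Y$, we can write $c=\kappa\circ u$ with $u:Y\to G(L)$.

(3) Graded pieces of different kinds have different Frobenius weights, so there are no nonzero maps between them. Hence $h$ respects the filtrations, and both $h$ and $h|_{V_pG_1}$ are determined by their graded pieces.

We may multiply $h$ by a positive integer. So assume its graded pieces $h_X,h_B,h_Y$ are integral. The existence of $h|_{V_pG_1}$ shows that $(h_X)_*[G_1]$ and $h_B^*[G_2]$ have the same image under (5.1). After a further multiplication they are equal. This gives $h_G:G_1\to G_2$ inducing $h_X$ and $h_B$, and then $V_p(h_G)=h|_{V_pG_1}$.

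The existence of $h$ now gives $\kappa h_Gu_1=\kappa u_2h_Y$. By injectivity of $\kappa$, a last multiplication gives $h_Gu_1=u_2h_Y$. The morphism $(h_Y,h_G)$ has the same graded pieces as $h$, so it induces $h$. ∎

### Necessity in Theorems A and B

Let $K$ have any characteristic and let $A/K$ be an abelian variety. Choose $L$ over which $A$ has split semistable reduction, with 1-motive $M$. By (U1), the isomorphisms $\gamma A_L\simeq A_L$ make $X$ and $Y$ into $\Gamma$-modules. They also make the special fibre $S$ of $B$ into a $\Gamma$-variety.

The graded pieces of $V_\ell A$ have Weil representations $X\otimes\omega$, $r(S)$ and $Y\otimes\mathbb C$, which have distinct weights. By (U1) and Proposition 5.1(1), we recover the known formula
$$\mathrm{WD}(V_\ell A)\simeq r(S)\oplus(Y\otimes\mathrm{Sp})\qquad\text{for all }\ell\ne\operatorname{char}K.\tag{5.2}$$
With (HT), this gives (B1)–(B3), (A3) and (A4). Condition (A1) is standard, and a polarisation gives (A2).

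## 6. Sufficiency in Theorem A

**Lemma 6.1.** *Suppose $V$ satisfies (A1) and $r=\mathrm{WD}(V)$ is pure. Choose $L$ such that $V$ is semistable over $L$ and $W_L$ acts trivially on $r_0$. Then there is a $G_K$-stable filtration $V''\subset V'\subset V$ such that:*

- *$V/V'$, $V'/V''$ and $V''$ have Weil representations $r_0$, $r_1$ and $r_2$;*
- *$V'/V''$ is crystalline over $L$;*
- *$G_L$ acts trivially on $V/V'$ and on $V''(-1)$.*

*Proof.* The weight decomposition $D=D(V)=D_0\oplus D_1\oplus D_2$ is cut out by rational polynomials in $\varphi^{f_L}$. So it is stable under $\varphi$ and $\Gamma$. The operator $N$ kills $D_1\oplus D_2$. The Hodge filtration has jumps in $\{-1,0\}$.

On $D_2$ we have $\varphi^{f_L}=q_L^{-1}$, so $t_N=-\dim D_2\le t_H$. On $D/(D_1\oplus D_2)$ we have $\varphi^{f_L}=1$, so $t_H\le0=t_N$. Weak admissibility gives the reverse inequality in both cases. Hence $D_2$ and $D_1\oplus D_2$ are weakly admissible subobjects. They define $V''$ and $V'$, and $N=0$ on all three graded pieces.

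On $D(V/V')$ and $D(V''(-1))$, the only filtration jump is $0$, and $\varphi^{f_L}=1$. By Hilbert 90 these modules have bases fixed by $\varphi$. So the corresponding representations of $G_L$ are trivial. ∎

Now let $V$ satisfy (A1)–(A4), with pairing $\psi$. Apply Lemma 6.1 and put
$$Y_p=V/V',\qquad U=V'/V'',\qquad X_p=V''(-1).$$
The projectors onto the $r_i$ are rational polynomials in $r(\Phi)$. So each $r_i$ is rational and satisfies (A4).

The form $\psi$ pairs $D_i$ perfectly with $D_{2-i}$, and is zero on the other pairs. Hence it induces a perfect alternating pairing on $U$, and a perfect $\Gamma$-invariant pairing $X_p\times Y_p\to\mathbb Q_p$.

**Step 1: the abelian part.** By Proposition 3.2, $D(U)\simeq D(S)$ for a $\Gamma$-variety $S$. By Proposition 4.2 we can identify $U|_{G_L}$ with $V_pB$ so that the pairing on $U$ is a $\mathbb Q$-polarisation and the maps $\alpha_\gamma$ for $U$ are algebraic.

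**Step 2: the lattices.** By purity, monodromy gives a $\Gamma$-isomorphism $n:Y_p\to X_p$. Put
$$b(y,y')=\psi(ny,y').$$
This form on $Y_p$ is perfect and $\Gamma$-invariant. It is symmetric, because on $D(V)$ we have $\psi(Ny,y')=-\psi(y,Ny')=\psi(Ny',y)$.

The representation $r_0$ of $\Gamma$ has a model over every completion of $\mathbb Q$:

- over $\mathbb Q_p$, it has the model $Y_p$;
- over $\mathbb R$, it has a model by the Frobenius–Schur theorem applied to $b$;
- over $\mathbb Q_\ell$ for $\ell\ne p$, it has a model by (A4), Lemma 2.1 and (S).

By (S) there is a $\mathbb Q[\Gamma]$-module $Y_{\mathbb Q}$ with an isomorphism $Y_{\mathbb Q}\otimes\mathbb Q_p\simeq Y_p$.

Choose an invariant positive definite form $b_0$ on $Y_{\mathbb Q}$. Let $\dagger$ be its adjoint involution on $E=\operatorname{End}_\Gamma(Y_{\mathbb Q})$. Then $b=b_0(h\,\cdot,\cdot)$ with $h=h^\dagger\in(E\otimes\mathbb Q_p)^\times$. By Lemma 2.3 we can change the isomorphism so that $b$ is rational and positive definite on $Y_{\mathbb Q}$.

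Put $X_{\mathbb Q}=n(Y_{\mathbb Q})$. This is a $\Gamma$-stable rational structure on $X_p$. Choose lattices $X\subset X_{\mathbb Q}$ and $Y\subset Y_{\mathbb Q}$.

**Step 3: the 1-motive.** We have now framed $V|_{G_L}$, and $n_V$ is rational by construction. By Proposition 5.1(1) and (2), $V|_{G_L}=V_pM$ for a 1-motive $M$ with $\nu_M=n$.

**Step 4: the polarisation.** View $\psi$ as a map $V_pM\to V_p(M^\vee)$. Its middle graded piece is a $\mathbb Q$-polarisation of $B$. Its two outer graded pieces are rational, because $\psi(X_{\mathbb Q},Y_{\mathbb Q})=b(Y_{\mathbb Q},Y_{\mathbb Q})\subset\mathbb Q$.

By Proposition 5.1(3), a positive multiple of $\psi$ is a morphism $\lambda:M\to M^\vee$. It induces a polarisation of $B$, and $\langle\nu_My,\lambda y'\rangle$ is a positive multiple of $b$. By (U2), $M$ uniformises an abelian variety $A'/L$, and $V_pA'=V|_{G_L}$.

**Step 5: descent.** Consider $\alpha_\gamma:V_p(\gamma M)\to V_pM$. Its middle graded piece is algebraic by Step 1. Its outer graded pieces are the actions of $\gamma$ on $X_p$ and $Y_p$, which preserve $X_{\mathbb Q}$ and $Y_{\mathbb Q}$.

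By Proposition 5.1(3) and (U1), $\alpha_\gamma$ comes from $\operatorname{Hom}^0(\gamma A',A')$. Lemma 4.1 now gives $A/K$ with $V_pA\simeq V$. This proves Theorem A. ∎

## 7. Sufficiency in Theorem B

In characteristic zero we must supply a Hodge filtration that is defined over $K$ itself.

**Lemma 7.1.** *Let $\operatorname{char}K=0$, and let $D$ be a semisimple $(\varphi,\Gamma)$-module with slopes in $[-1,0]$. Then $D\simeq D(U)$ for a representation $U$ of $G_K$ that is crystalline over $L$ and satisfies (A1). If $D$ has a perfect alternating pairing of $(\varphi,\Gamma)$-modules with values in $D(\mathbb Q_p(1))$, then $U$ can be chosen to satisfy (A2).*

*Proof.* First let $D$ be simple. The integer $e=-t_N(D)$ lies between $0$ and $\dim D$. Choose a subspace of codimension $e$ in the $K$-vector space $D_K=(L\otimes_{L_0}D)^\Gamma$. Let $\mathrm{Fil}^0$ be its $L$-span, and put $\mathrm{Fil}^{-1}=L\otimes D$ and $\mathrm{Fil}^1=0$.

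Then $t_H=t_N$, and there are no proper nonzero $\Gamma$-stable subobjects. So $D$ is weakly admissible, and it defines $U$. Taking direct sums proves the first assertion.

If $D$ is simple and has a pairing, then $e=\frac12\dim D$. Choose the subspace of $D_K$ to be Lagrangian. The pairing then respects the filtration, so it gives (A2).

For general $D$ with a pairing, take a simple submodule $D'$. The pairing on $D'$ is perfect or zero. If it is perfect, split off $D'$ orthogonally and treat it as above.

If it is zero, choose a complement $D''$ to $D'^\perp$ in $D$. Then $D''\simeq D'^\vee(1)$, and the pairing is perfect on $D'\oplus D''$. Split off this submodule orthogonally. It is realised by $U'\oplus U'^\vee(1)$, where $D(U')\simeq D'$, and this representation satisfies (A1) and (A2). In both cases we conclude by induction on $\dim D$. ∎

Now let $V$ satisfy (B1)–(B3). By (HT), for suitable $L$ we have $r_1=r(S)$ and $r_0=Y_{\mathbb Q}\otimes\mathbb C$, with $S$ a $\Gamma$-variety and $Y_{\mathbb Q}$ a $\mathbb Q[\Gamma]$-module.

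*The part $r_0\otimes\mathrm{Sp}$.* Let $\mathcal T/K$ be a Tate curve. Apply Lemma 4.1 to the representation $Y_{\mathbb Q}\otimes V_\ell\mathcal T$ and the abelian variety $\mathcal T_L^{\dim Y_{\mathbb Q}}$. The $\alpha_\gamma$ are given by rational matrices, so they are algebraic. We get $A_0/K$ with Weil–Deligne representation $r_0\otimes\mathrm{Sp}$.

*The part $r_1$, in characteristic $0$.* The module $D(S)$ is semisimple by Lemma 2.2. An invariant $\mathbb Q$-polarisation gives it a perfect alternating pairing. Lemma 7.1, Proposition 4.2 and Lemma 4.1 give $A_1/K$ with $\mathrm{WD}(V_pA_1)\simeq r_1$. By (5.2), also $\mathrm{WD}(V_\ell A_1)\simeq r_1$.

*The part $r_1$, in characteristic $p$.* Here $k_L$ is a $\Gamma$-stable subfield of $L$. Apply Lemma 4.1 to the representation $V_\ell S$ and the abelian variety $S\times_{k_L}L$. We have $\alpha_\gamma=a_\gamma$, so we again get $A_1/K$ with $\mathrm{WD}(V_\ell A_1)\simeq r_1$.

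Thus $A=A_0\times A_1$ satisfies $\mathrm{WD}(V_\ell A)\simeq\mathrm{WD}(V)$. Weil–Deligne representations over $\mathbb Q_\ell$ that are isomorphic over $\mathbb C$ are isomorphic over $\mathbb Q_\ell$. An $\ell$-adic representation is determined by its Weil–Deligne representation [D, §8]. Hence $V_\ell A\simeq V$. ∎

## 8. The corollaries and an example

**Proof of Corollary C.** Necessity follows from Theorem A and (5.2). Conversely, the $V_\ell$ supply the models required in (A4). Theorem A gives $A$ with $V_pA\simeq V_p$. For $\ell\neq p$, formula (5.2) gives $\mathrm{WD}(V_\ell A)\simeq\mathrm{WD}(V_\ell)$, so $V_\ell A\simeq V_\ell$. ∎

**Proof of Corollary D.** Both conditions pass to direct summands, so they are necessary.

Conversely, apply Lemma 6.1, and put $U=V'/V''$ and $Y_p=V/V'$. By Proposition 3.1, $r_1$ embeds in some $r(S)$. By Lemmas 2.2 and 7.1, $D(S)\simeq D(U)\oplus D(U')$ for some $U'$ that is crystalline over $L$ and satisfies (A1). Choose $Y'$ with $Y_p\oplus Y'\simeq\mathbb Q_p[\Gamma]^n$, and put
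$$V^+=V\oplus U'\oplus(Y'\otimes V_p\mathcal T).$$
Its Weil–Deligne representation is $r(S)\oplus(\mathbb Q[\Gamma]^n\otimes\mathrm{Sp})$. So $V^+\oplus(V^+)^\vee(1)$ satisfies (A1)–(A4). ∎

**Proof of Corollary E.** The determinant condition gives (A2) when $\ell=p$. So we need only examine (A4), (B2) and (B3) for a pure rational $r$ of dimension two and determinant $\omega$. If $r_0\ne0$, then $r_0$ is a character of order at most two, and all three conditions hold. Assume from now on that $r=r_1$.

*Reducible case.* Here $r=\chi\oplus\bar\chi$. The algebra $R_\chi$ is a field, so (A4) holds. If $\chi=\bar\chi$, then $F=\mathbb Q$ and $d(\chi)=2$, so (B3) holds.

Otherwise $F$ is imaginary quadratic, and (B3) says that
$$[F_v:\mathbb Q_p]\,\frac{\operatorname{ord}_v\chi(\Phi)}{\operatorname{ord}_vq}\in\mathbb Z\qquad\text{for all }v\mid p.$$
This is automatic if $p$ does not split in $F$. If $p$ splits, it says that $\chi(\Phi)$ is a unit at one of the two places above $p$. That is equivalent to $p\nmid\operatorname{tr}r(\Phi)$.

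*Irreducible case.* Here $R=R_r$ is a quaternion algebra over $\mathbb Q$. It is definite, because $r\otimes\omega^{-1/2}$ has finite irreducible image in $\mathrm{SL}_2(\mathbb C)$. We claim that $R$ splits at every prime other than $p$. By reciprocity it is then ramified exactly at $p$ and $\infty$, which gives (A4) and $d(r)=1$.

The finite group $J=r(I)\subset R^\times$ is cyclic of order $1,2,3,4$ or $6$, or is one of $Q_8$, $\mathrm{SL}_2(\mathbb F_3)$ and $C_3\rtimes C_4$. It has a normal Sylow $p$-subgroup with cyclic quotient. In the three noncyclic cases this forces $p=2,2,3$ respectively. Then $J$ spans $R$, which is $(-1,-1)_{\mathbb Q}$ in the first two cases and $(-3,-1)_{\mathbb Q}$ in the third. The claim follows.

If $J$ is cyclic, irreducibility forces $|J|\in\{3,4,6\}$, with $\Phi$ acting by inversion. Then $r(\Phi)$ has trace zero and square $-q$. So $R=(-c,-q)_{\mathbb Q}$, where $c=4$ if $|J|=4$ and $c=3$ otherwise. This algebra splits at all primes not dividing $cp$. If $p\nmid c$, the action of Frobenius on tame inertia gives $-q\equiv1\pmod c$. Then $-q$ is a local norm from $\mathbb Q(\sqrt{-c})$ at the prime dividing $c$. This proves the claim. ∎

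The last example shows that the obstruction (A4) has unbounded order over every $p$-adic field. Cyclic algebras of this kind underlie Volkov's "Tate type" condition in [V2].

**Example 8.1.** *Let $K/\mathbb Q_p$ be finite and let $m\ge8$ be even. There is a $V$ satisfying (A1)–(A3) such that $V^{\oplus j}$ is the Tate module of an abelian variety over $K$ if and only if $m\mid j$.*

By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $m$. It divides $q^{m/2}+1$. Let $t$ be a primitive root modulo $\ell$. Choose an integer $a\equiv t+t^{-1}\pmod\ell$ with $|a|\le\ell$ and $p\nmid a$. Then $|a|<2q^{m/2}$.

Let $\pi\in\mathbb Z_p^\times$ be the unit root of $x^2-ax+q^m$. The field $\mathbb Q(\pi)$ is imaginary quadratic. The prime $\ell$ splits in it, and $\pi\equiv t^{\pm1}$ at the two places above $\ell$.

Put $U=\mathbb Q_p\otimes\mathbb Q(\zeta_\ell)$, and let $\sigma$ be its automorphism $\zeta_\ell\mapsto\zeta_\ell^q$. As $U$ is an unramified algebra, it has an integral unit $c$ with $\prod_{i=0}^{m-1}\sigma^i(c)=\pi$. Let $I$ act on $U$ through a surjection onto $\mu_\ell$, and let $\Phi$ act by $c\sigma$. This action preserves a lattice and extends to $G_K$. Inertia has finite image, and $\Phi^m$ acts by $\pi$.

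Put $V=U\oplus U^\vee(1)$. Then $\mathrm{WD}(V)$ is the sum, with multiplicity one, of all conjugates of an irreducible $\rho$ of dimension $m$ and weight one. So (A1)–(A3) hold.

The algebra $R_\rho$ is the cyclic algebra $(\mathbb Q(\zeta_\ell,\pi)/F,\sigma,\pi)$, where $F$ is the fixed field of $\sigma$. At each $v\mid\ell$, this extension is totally and tamely ramified of degree $m$, with residue field $\mathbb F_\ell$. Since $\pi$ reduces to a generator of $\mathbb F_\ell^\times$, the invariant $\operatorname{inv}_vR_\rho$ has order $m$. The assertion follows from (S) and Theorem A.

## References

- [Be] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).
- [BK] S. Bloch, K. Kato, *$L$-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).
- [Bo1] G. Bosco, *The 3-adic representations arising from elliptic curves over $\mathbb Q_3$ with potential good reduction*, arXiv:2302.13592.
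- [Bo2] G. Bosco, *Wild potential good reduction of low dimensional Abelian varieties*, thesis, Université de Mons.
- [CF] P. Colmez, J.-M. Fontaine, *Construction des représentations $p$-adiques semi-stables*, Invent. Math. 140 (2000).
- [CFF] J. Castro-Moreno, E. Florit, N. Freitas, *On inertial types of elliptic curves*, arXiv:2512.05023.
- [D] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, Lecture Notes in Math. 349 (1973).
- [DFV] L. Dembélé, N. Freitas, J. Voight, *On Galois inertial types of elliptic curves over $\mathbb Q_\ell$*, arXiv:2203.07787.
- [F1] J.-M. Fontaine, *Sur certains types de représentations $p$-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti–Tate*, Ann. of Math. 115 (1982).
- [F2] J.-M. Fontaine, *Représentations $p$-adiques semi-stables*, Astérisque 223 (1994).
- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer (1990).
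- [Ka] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868 (1981).
- [Ki] M. Kisin, *Crystalline representations and $F$-crystals*, Progr. Math. 253 (2006).
- [Kon] A. Konstantinou, *Curves with absolutely irreducible Tate modules over $p$-adic fields*, arXiv:2611.09393.
- [Kot] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992).
- [P] S. Philip, *The local obstruction to semi-stable reduction for abelian varieties*, Math. Research Reports 7 (2026), 45–58.
- [Ra] M. Raynaud, *1-motifs et monodromie géométrique*, Astérisque 223 (1994).
- [Ri] K. Ribet, *Abelian varieties over $\mathbb Q$ and modular forms*, Progr. Math. 224 (2004).
- [ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).
- [T1] J. Tate, *Endomorphisms of abelian varieties over finite fields*, Invent. Math. 2 (1966).
- [T2] J. Tate, *Classes d'isogénie des variétés abéliennes sur un corps fini (d'après T. Honda)*, Sém. Bourbaki 352 (1968).
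- [T3] J. Tate, *$p$-divisible groups*, Proc. Conf. Local Fields (Driebergen), Springer (1967).
- [V1] M. Volkov, *Les représentations $\ell$-adiques associées aux courbes elliptiques sur $\mathbb Q_p$*, J. reine angew. Math. 535 (2001).
- [V2] M. Volkov, *A class of $p$-adic Galois representations arising from abelian varieties over $\mathbb Q_p$*, Math. Ann. 331 (2005); arXiv:math/0305314.
- [V3] M. Volkov, *Abelian surfaces with supersingular good reduction and non semisimple Tate module*, arXiv:2301.05564.
- [WM] W. Waterhouse, J. Milne, *Abelian varieties over finite fields*, Proc. Sympos. Pure Math. 20 (1971).
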